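\documentclass[letterpaper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,titlesec}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\titleformat{\section}[block]{\normalfont\filcenter}{\large\Roman{section}.}{.7em}{\large\scshape}
\titleformat{\subsection}[runin]{\normalfont}{\bfseries\thesubsection.}{.5em}{\itshape}[.]
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
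\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathcal F}
\newcommand{\Nc}{\mathcal N}
\newcommand{\sg}{\mathsf s}
\newcommand{\bi}{\mathbf i}
\newcommand{\bk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\begin{document}
\title{\bfseries\scshape Eigenstate thermalization for the Sachdev--Ye--Kitaev model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong eigenstate thermalization hypothesis for the Sachdev--Ye--Kitaev (SYK) Hamiltonian of $N$ Majorana fermions with $q$-body interactions, for even $q$ between $(\log N)^{100}$ and $N^{1/100}$. With probability at least $1-\e^{-N^2}$, every nonempty product of at most $q$ distinct fermions has matrix elements $O((\log N)^{30}q^{-1/2})$ between \emph{all} eigenvectors whose energies lie in the central $70\%$ of the spectral range. More generally, every initial state with such energies thermalizes, in time average, within a time polynomial in $q$. Each of these eigenvectors also has the thermal two-point function predicted by Maldacena and Stanford. The proof is a scattering argument in the Fock space of the random couplings.
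\end{abstract}

\section{Introduction and main results}

The SYK model was introduced by Kitaev \cite{Kit15} as a fermionic version of the random magnet of Sachdev and Ye \cite{SY93}. For Majorana fermions $\gamma_1,\dots,\gamma_N$ and $M=\binom Nq$, its Hamiltonian is
\[
H_q=\frac{\ii^{\binom q2}}{\sqrt M}\sum_{i_1<\dots<i_q}J_{i_1,\dots,i_q}\gamma_{i_1}\cdots\gamma_{i_q},
\qquad J_{i_1,\dots,i_q}\sim\mathcal N(0,1)\ \text{i.i.d.}
\]
It has become a standard example of an isolated quantum system that is chaotic and is expected to act as its own heat bath \cite{MS16}.

The usual explanation of such behavior is the \emph{eigenstate thermalization hypothesis} (ETH) of Deutsch and Srednicki \cite{Deu91,Sre94}. It says that few-body observables cannot distinguish a single eigenvector from the thermal state of the same energy, and that their off-diagonal matrix elements are small. The weak form of ETH allows a vanishing fraction of exceptional eigenvectors. It holds in considerable generality \cite{BKL10,Mor16}, even for free fermions \cite{Mag16,HH22}, and does not imply thermalization, since an initial state may be built from the exceptions. The \emph{strong} form allows no exceptions. It was proved for Wigner matrices in \cite{CES21} and for translation invariant spin systems with interactions of maximal order in \cite{SHRE23}. Both ensembles have at least as many random parameters as eigenvectors. For the SYK model, ETH is supported by the numerical work \cite{SV17,HLZ18,HM19}.

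The spectrum and thermodynamics of $H_q$ are by now understood at leading order. The global law is due to Feng, Tian and Wei \cite{FTW19}. The free energy was computed at high temperature in \cite{GPSZ26} and at all temperatures by He \cite{He26a}, and the spectral edge was located in \cite{BKM26,He26a}. Fast mixing of a dissipative dynamics at high temperature was shown in \cite{CZZ26}.

Less is known about eigenvectors. Benigni and Cipolloni \cite{BC26} proved a mesoscopic local law and the first delocalization bound, as a step toward eigenstate thermalization. He \cite{He26b} then derived complete delocalization from the rotation invariance of the model. His theorem also covers $q=2$, where strong ETH is false (Remark~\ref{rem:free}), so ETH requires an input of a different kind. The goal of this work is to prove strong ETH in a range of interaction orders that starts at a power of $\log N$. At the lower end of this range there are $2^{N/2}$ eigenvectors and only quasi-polynomially many couplings. To our knowledge, strong ETH was not known for any $q\ll\sqrt N$.

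Our proof does not use the resolvent. As in \cite{BKM26,He26a,BKN+26}, we write each coupling as $J_A=a_A+a_A^*$, where $a_A=\partial/\partial J_A$. This turns $H_q$ into a deterministic operator on a bosonic Fock space, and a norm bound there controls all eigenvectors at once. Those works bound the Hamiltonian itself, while we study its dynamics. A positive commutator estimate, in the spirit of \cite{Mou81}, splits any state at most times into an outgoing part, which creates bosons at a steady rate, and an incoming part, which is its time reverse. In the physics literature the bosons are called chords, and their number is read as the length of a wormhole \cite{BINT19,Lin22}. In an outgoing state, each fermion is damped by the bosons that it has just emitted. It could only be kept out of equilibrium by bosons that were already present in the initial state.

The main step is to show that these bosons become invisible exponentially fast, whatever the initial state is. Their effect is described by the gradient of the initial state in $J$, transported by the dynamics. A general vector field need not decay in this way, but a gradient has no curl. Exchanging two derivatives closes the evolution equation and gains a factor $q^{-1/2}$, which is just enough for damping to win. This can be viewed as a form of the butterfly effect of \cite{SS14}: fine tuning that should act at a late time cannot be hidden in an outgoing state. The estimate is needed well beyond the scrambling time $\log N$, so we work with time-ordered products and use no Lieb--Robinson bound.

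The results leave natural questions open. Fixed $q$ is not covered, nor are the outer parts of the spectrum, and our error is far larger than the one predicted in the physics literature.

\subsection{Definition of the model}
Let $N$ and $q$ be even and $D=2^{N/2}$. The $\gamma_j$ are Hermitian operators on $\mathbb C^D$ with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$, and $\tr=D^{-1}\Tr$. For $B=\{i_1<\dots<i_k\}\subset[N]$ let $\Gamma_B=\ii^{\binom k2}\gamma_{i_1}\cdots\gamma_{i_k}$. We assume throughout that
\begin{equation}\label{eq:range}
(\log N)^{100}\le q\le N^{1/100},
\end{equation}
and have not optimized the exponents. The dynamics is generated by
\[
H=\sigma\sum_{|A|=q}J_A\Gamma_A,\qquad \hbar=\frac{2q^2}{N},\qquad \sigma^2=\frac{q!}{\hbar N^q}.
\]
Thus $H=(1+O(\hbar))\hbar^{-1/2}H_q$, and one interaction term decorrelates in a time of order one. Let $(\psi_a)$ be any orthonormal eigenbasis of $H_q$, with eigenvalues $\lambda_a$. For $\varepsilon\in(0,1)$ set
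\[
I_\varepsilon=\Big\{\lambda:\ |\lambda|\le(1-\varepsilon)\frac{\sqrt N}{q}\Big\},\qquad
W=\lceil(\log N)^2\rceil,\qquad \delta=\frac{W^{15}}{\sqrt q}.
\]
Note that $\delta\le2q^{-1/5}$. Most eigenvalues are of order one, and the extreme ones are $\pm(1+o(1))\sqrt{2N}/q$ \cite{BKM26}. Hence $I_\varepsilon$ is a fraction $(1-\varepsilon)/\sqrt2$ of the spectral range. Our main result is the following.

\begin{theorem}\label{thm:eth}
Let $\varepsilon\in(0,1)$ and assume \eqref{eq:range}. There is $C$, depending only on $\varepsilon$, such that for $N$ large enough, with probability at least $1-\e^{-N^2}$,
\[
\max_{1\le|B|\le q}\ \max_{\lambda_a,\lambda_b\in I_\varepsilon}|\langle\psi_a,\Gamma_B\psi_b\rangle|\le C\delta
\]
for every choice of the eigenbasis.
\end{theorem}

\begin{corollary}\label{cor:sub}
On the same event, every operator $O$ in the algebra generated by $k\le q$ of the fermions satisfies
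\[
|\langle\psi_a,O\psi_b\rangle-\delta_{ab}\tr O|\le C2^{k/2}\delta\,\|O\|\qquad\text{for all }\lambda_a,\lambda_b\in I_\varepsilon.
\]
In particular, all these eigenvectors are asymptotically maximally mixed on every set of at most $\frac14\log_2q$ fermions.
\end{corollary}

\begin{remark}\label{rem:free}
For $q=2$ there is a Haar distributed real frame $(u_k,v_k)_{k\le N/2}$ such that the eigenvectors are labelled by $N/2$ signs and $\langle\psi,\Gamma_{\{1,2\}}\psi\rangle=\sum_k\pm(u_k(1)v_k(2)-u_k(2)v_k(1))$. Making all terms positive gives an expectation of order one. These signs are independent of the one-particle energies, so the eigenvector lies in the bulk. Thus Theorem~\ref{thm:eth} cannot follow from rotation invariance alone.
\end{remark}

We deduce Theorem~\ref{thm:eth} from a dynamical statement. The initial states in it are arbitrary and may depend on the couplings.

\begin{theorem}\label{thm:dyn}
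Under the same assumptions, the following holds with probability at least $1-\e^{-N^2}$. For all unit vectors $\phi,\phi'$ in the range of $\one_{I_\varepsilon}(H_q)$, all $1\le|B|\le q$ and all $T\ge q^3$,
\[
\frac1T\int_0^T\big|\langle\e^{-\ii tH}\phi',\Gamma_B\e^{-\ii tH}\phi\rangle\big|\dd t\le C\delta .
\]
\end{theorem}

For polylogarithmic $q$ this time is polylogarithmic in $N$. Along the way we identify the two-point function in each eigenvector. For $|v|<\pi/2$ let
\begin{equation}\label{eq:Sigma}
\Sigma_v(t)=\frac{\cos^2v}{\cosh^2(t\cos v-\ii v)},\qquad\text{so that}\qquad
\frac{\Sigma_v'(t)}{\Sigma_v(t)}=2\ii\sin v-2\int_0^t\Sigma_v,\qquad \int_0^\infty\Sigma_v=\e^{\ii v}.
\end{equation}
This is the large-$q$ thermal two-point function of \cite{MS16}, with $v$ parametrizing the temperature.

\begin{theorem}\label{thm:two}
Under the same assumptions, let $\sin v_a=q\lambda_a/\sqrt{2N}$. With probability at least $1-\e^{-N^2}$, for all $\lambda_a\in I_\varepsilon$ and $0\le t\le W$,
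\[
\Big|\frac1M\sum_{|A|=q}\langle\psi_a,\e^{\ii tH}\Gamma_A\e^{-\ii tH}\Gamma_A\psi_a\rangle-\Sigma_{v_a}(t)\Big|\le C\delta.
\]
\end{theorem}

That this averaged function depends only on the energy agrees with the instantaneous thermalization found at large $q$ in \cite{EKSS17}. Theorems~\ref{thm:eth} and~\ref{thm:dyn} concern individual observables and need considerably more.

\section{Proof of the two-point function asymptotics}

Constants $c,C$ depend only on $\varepsilon$. We set $K=W^{10}$ and call a quantity \emph{negligible} if it is $O(\e^{-cW^5})$. Negligible additive errors are usually not written. We fix an energy $E$ with $|\hbar E|\le(1-\varepsilon/2)\sqrt2$ and put $\hbar E=2\sin v$ and $\Sigma=\Sigma_v$. Then
\begin{equation}\label{eq:cos}
\cos v\ge2^{-1/2}+c,\qquad |\Sigma(t)|\asymp\e^{-2t\cos v}\quad(t\ge0).
\end{equation}

Let $\F_n$ be the space of $\mathbb C^D$-valued polynomials in $J$ of degree at most $n$, with the Gaussian inner product. We work on $\F=\F_{n_0}$ with $n_0=N^7$, and take adjoints within $\F$. Let $a_A=\partial/\partial J_A$ and $\hat n=\sum_Aa_A^*a_A$. From now on $H$ is the compression to $\F$ of multiplication by the random matrix, which we denote by $H(J)$.

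Elements of $[N]$ are called \emph{labels}. We write $\Av$ for the average over independent uniform labels, and $L^2$ norms in labels refer to this average. For $\bi\in[N]^q$, let $\one(\bi)$ be the indicator that its entries are distinct. Put $z(\bi)=\sigma^{-1}a_A\Gamma_A$ if $\bi$ enumerates a $q$-set $A$, and $z(\bi)=0$ otherwise. For $\bx\in[N]^r$ define
\[
z_{\bx}=\Av_{\bi'}z(\bx,\bi'),\qquad z=z_\emptyset,\qquad \Nc_r=\Av_{\bx}z_{\bx}^*z_{\bx},\qquad \Pi=\ii(z-z^*).
\]
Then $\hbar H=z+z^*$, $\Pi=\ii[H,\hbar\hat n]$ and $\Nc_0\le\dots\le\Nc_q=\hbar\hat n$. We identify a set or tuple of labels with the sum of the corresponding basis vectors in $\mathbb F_2^N$, and set $\sg(V,V')=(-1)^{V\cdot V'}$. Conjugation by $\Gamma_V$ is denoted by $\tau_V$, so that $\tau_Vz(\bi)=\sg(\bi,V)z(\bi)$. We have
\begin{equation}\label{eq:ccr}
z(\bi)z(\bk)=\sg(\bi,\bk)z(\bk)z(\bi),\qquad
z(\bi)z(\bk)^*=\sg(\bi,\bk)z(\bk)^*z(\bi)+\sigma^{-2}\one_{\bi\sim\bk},
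\end{equation}
where $\bi\sim\bk$ means that both enumerate the same $q$-set. The second relation holds on $\F_{n_0-1}$. For distinct $x_1,\dots,x_k$,
\begin{equation}\label{eq:diff}
\prod_{a\le k}(\tau_{x_a}-1)z=\frac{(-2)^kq!}{(q-k)!\,N^k}z_{\bx},\qquad\text{and so}\qquad(\tau_j-1)H=-\frac{z_j+z_j^*}{q}.
\end{equation}

Two elementary facts will be used often. First, a Hilbert space valued function $f$ of $p$ labels has an orthogonal Hoeffding decomposition $f=\sum_df^{=d}$. Here $f^{=d}$, the part of \emph{degree} $d$, is a sum of functions that depend on $d$ labels and have mean zero in each. If $f$ is symmetric, then
\begin{equation}\label{eq:hoeff}
\|\Av[f\mid\text{first $r$ labels}]\|^2=\sum_d\binom rd\binom pd^{-1}\|f^{=d}\|^2 .
\end{equation}
Second, consider an average over tuples $\bi,\bk$ of lengths $p,m$ of an expression that is symmetric in each tuple and vanishes if either has a repeated entry. Since $(-1)^n=\sum_s(-2)^s\binom ns$, in such an average we may substitute
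\begin{equation}\label{eq:sign}
\sg(\bi,\bk)\ \longrightarrow\ \sum_{s\ge0}(-2)^s\binom ps\binom ms s!\;\one_{i_1=k_1,\dots,i_s=k_s}.
\end{equation}

We start with a priori bounds. The bound on $\|z\|$ is close to those in \cite{BKM26,He26a}, and its mechanism goes back to \cite{BS91}. Let $Q=1-\Av$, and define $L_r:L^2([N];\F)\to L^2([N]^r;\F)$ by $(L_r\phi)(\bx)=\Av_jz_{j\bx}\phi(j)$.

\begin{lemma}\label{lem:apriori}
\textup{(i)} $\|\Nc_{q-m}\|\le C(q/m)^2$ for $W\le m\le q$, and $\|\Nc_r-\Nc_0\|\le Cr/q$ for $r\le q/2$.

\textup{(ii)} $\|z\|\le1+C\hbar$. On $\F_{n_0-2}$ we have $[z,z^*]=\hbar(1-\Nc_1)+O(\hbar^2)$ and $[\Nc_1,\Pi]=O(N^{-2/5})$.

\textup{(iii)} $\hbar^{-1}\|\prod_{a\le k}(\tau_{x_a}-1)z\|\le(Cq^{-1/2})^k$ for distinct $x_a$ and $1\le k\le q/2$. In particular $\|z_j\|\le C\sqrt q$.

\textup{(iv)} $\|L_r\|\le C\sqrt q$ for $r\le q-\sqrt q$, and $\|QL_r\|\le\sqrt{2r}+o(1)$ for $1\le r\le W$.
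\end{lemma}

\begin{proof}
Fix a tuple $I$ of $k\le2$ distinct labels and write $p=q-k=r+m$. Put $\Nc_{I,r}=\Av_{\bx\in[N]^r}z_{I\bx}^*z_{I\bx}$ and $\kappa_k=\hbar N^kp!/q!$. Then $\kappa_0=\hbar$, $\kappa_1=2q$, $\kappa_2\le CN$ and $\Nc_{I,p}\le\kappa_k\hat n$. Let $g\in L^2([N]^r;\F)$, and let $\Sym g$ be its symmetrization as a function of $p$ labels. We claim that
\begin{equation}\label{eq:normal}
\|\Av_{\bx}z_{I\bx}^*g(\bx)\|^2\le\kappa_k\|\Sym g\|^2+\sum_{s=0}^m(-1)^{k+s}\mu_s\mathcal E_s,\qquad \mu_s=\Big(\frac2N\Big)^s\binom ms^2s!,
\end{equation}
where, with $\bu\in[N]^s$,
\[
\mathcal E_s=\Av_{\bx,\by,\bu}\sg(\bx,\by)\big\langle(\tau_{\bx}z_{I\by\bu})g(\bx),(\tau_{\by}z_{I\bx\bu})g(\by)\big\rangle .
\]
Indeed, the left side only increases if the truncation at $n_0$ is removed, and then \eqref{eq:ccr} applies to $\bi=(I,\bx,\bi')$ and $\bk=(I,\by,\bk')$. When both have distinct entries,
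$\sg(\bi,\bk)=(-1)^k\sg(\bx,\by)\sg(\bi,\by)\sg(\bk,\bx)\sg(\bi',\bk')$,
and we use \eqref{eq:sign} on the last factor. By Cauchy--Schwarz,
\[
|\mathcal E_s|\le\Av_{\by}\langle g(\by),(\tau_{\by}\Nc_{I,r+s})g(\by)\rangle,\qquad
|\mathcal E_1-\mathcal E_0|\le\|\Nc_{I,r+1}-\Nc_{I,r}\|\,\|g\|^2 .
\]

Suppose that $m\le p/2$ and $0.9^mn_0\le1$. Splitting \eqref{eq:hoeff} at $d=p/10$ gives $\Nc_{I,r+s}\le(5/4)^s\Nc_{I,r}+0.9^{-s}\kappa_k$. The supremum of the left side of \eqref{eq:normal} over unit vectors $g$ is $b=\|\Nc_{I,r}\|$. Since $\mu_s\le\mu_1^s$ and $\mu_1=2m^2/N$, we get
\[
b\le\kappa_k+(1-\mu_1)b+\mu_1(b/4+2\kappa_k)+C\mu_1^2(b+\kappa_k),
\]
and therefore
\begin{equation}\label{eq:NI}
\|\Nc_{I,p-m}\|\le C\kappa_kN/m^2 .
\end{equation}
By monotonicity this extends to $p/2\le m\le p$. The case $k=0$ is the first part of (i). The second part follows because \eqref{eq:hoeff} gives $\Nc_r-\Nc_0\le(2r/q)\Nc_{q/2}$.

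For $r=0$ we have $\mathcal E_s=\langle g,\Nc_{I,s}g\rangle$. If $k=1$, the term $s=0$ in \eqref{eq:normal} is nonpositive and the others add up to $O(\kappa_1)\|g\|^2$ by \eqref{eq:NI}. Hence $\|z_j\|^2\le Cq$. If $k=2$, \eqref{eq:NI} gives $\|z_I\|\le CN/q$. For every length $k$ we also have $\|z_{\bx}\|\le N^{k/2}\|\Nc_k\|^{1/2}$, so the quantity in (iii) is at most
\begin{equation}\label{eq:crude}
N(2q/\sqrt N)^k\|\Nc_k\|^{1/2}.
\end{equation}
This suffices for $k\ge3$, and (iii) follows from \eqref{eq:diff}.

For $k=r=0$, \eqref{eq:normal} reads $zz^*\le\hbar+z^*z-\hbar\Nc_1+O(\hbar^2)$, with equality on $\F_{n_0-1}$ because $\Av\one(\bi)=1-O(\hbar)$. As $\Nc_1\ge z^*z$, this gives $\|z\|^2\le1+C\hbar$. Next, \eqref{eq:ccr} gives $[z_j,H]=\Av[(\tau_{\bi}H-H)z(\bi)+\one(\bi)\mid i_1=j]$. Expand $\tau_{\bi}=\prod_a(1+(\tau_{i_a}-1))$ and use \eqref{eq:crude} and (i). This bounds $\Psi\mapsto([z_j,H]\Psi)_j$ by $Cq^2\sqrt N$, so $[\Nc_1,\hbar H]=O(N^{-2/5})$. Conjugation by $\e^{\ii\pi\hat n/2}$ fixes $\Nc_1$ and maps $\hbar H$ to $-\Pi$, which proves (ii).

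For (iv), average \eqref{eq:normal} over $I=j$. The left side becomes $\|L_r^*g\|^2$, and $\Av_j|\mathcal E_s|\le\|\Nc_{r+s+1}\|\|g\|^2$. With (i) this gives the first bound. Now let $r\le W$ and $\Av g=0$. Then $\|\Sym g\|^2\le\frac r{q-1}\|g\|^2$, by \eqref{eq:hoeff} and duality. In $\Av_j\mathcal E_0$ we may replace $\tau_{\by}z_{j\bx}$ and $\tau_{\bx}z_{j\by}$ by $z$, by (i) and (iii), and then $\sg(\bx,\by)$ by $1$. The cost is $O(\sqrt{r/q})\|g\|^2$, and what remains is $\|z\Av g\|^2=0$. The terms $s\ge1$ are $O(\hbar)\|g\|^2$.
\end{proof}

In particular $\|H\|\le N/2$. The next lemma brings estimates on $\F$ back to random matrices.

\begin{lemma}\label{lem:transfer}
Let $X(J)$ be a matrix polynomial of degree at most $N^3/2$ whose compression to $\F_{N^5}$ has norm at most $b$. Then $\mathbb P(\|X(J)\|>2b)\le D4^{-N^2}$.
\end{lemma}

\begin{proof}
The number $\mathbb E\Tr(X^*X)^{N^2}$ is a sum of $D$ matrix elements between constant polynomials, and all intermediate vectors lie in $\F_{N^5}$. So it is at most $Db^{2N^2}$, and Markov's inequality applies.
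\end{proof}

We now set up time-ordered products. Fix a horizon $T\le W$. For $s,t\in[0,T]$, the \emph{leg} $j[s,t]=j[t,s]$ is the path $[0,T]\to\mathbb F_2^N$ that equals $j$ between $s$ and $t$ and vanishes elsewhere. Thus $j[s,t]+j[t,u]=j[s,u]$. We write $\bk[s,t]=\sum_ak_a[s,t]$. If $S$ is a sum of $|S|$ legs, let $U_{t,s}(S)$ solve
\[
\ii\partial_tU_{t,s}(S)=(\tau_{S(t)}H)\,U_{t,s}(S),\qquad U_{s,s}(S)=1,
\]
and put $U(S)=U_{T,0}(S)$. Up to a sign, $U(S)$ is $\e^{-\ii TH}$ with a fermion placed at each endpoint of each leg. \emph{Inserting} $Y$ at time $t$ means replacing $U(S)$ by $U(S;Y,t)=U_{T,t}(S)YU_{t,0}(S)$. By \eqref{eq:diff} and \eqref{eq:ccr}, for $s<t$,
\begin{align}
q\,\partial_tU(S+j[s,t])&=\ii\,U\big(S+j[s,t];\tau_{S(t)}(z_j+z_j^*),t\big),\label{eq:leg}\\
U(S;z(\bk),t)&=U(S+\bk[0,t])z(\bk)-\ii\one(\bk)\int_0^t\sg(\bk,S(u))U(S+\bk[u,t])\dd u,\label{eq:down}\\
U(S;z(\bk)^*,t)&=z(\bk)^*U(S+\bk[t,T])-\ii\one(\bk)\int_t^T\sg(\bk,S(u))U(S+\bk[u,t])\dd u.\label{eq:up}
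\end{align}
All expressions are Lipschitz in the endpoints, and derivatives are taken away from the endpoints of other legs. We apply \eqref{eq:down} and \eqref{eq:up} only to vectors in $\F_{2N^6}$. By the Dyson series, their evolutions stay within $\e^{-N}$ of $\F_{3N^6}$, so the failure of \eqref{eq:ccr} at $\hat n=n_0$ is negligible.

We measure operators in the exponentially weighted norms (compare \cite{CT73})
\[
\|Y\|_y=\|\e^{y\hbar\hat n}Y\e^{-y\hbar\hat n}\|,\qquad y\in\{0,\tfrac12\}.
\]
The conjugation multiplies $z(\bi)$ by $\e^{-y\hbar}$ and turns $H$ into $H+y(z^*-z)+O(\hbar)$. Hence
\begin{equation}\label{eq:nu}
\|U_{t,s}(S)\|_y\le\e^{\nu(t-s)},\qquad\nu=1.1 .
\end{equation}
The \emph{column} and \emph{row} norms of an operator valued function $Y(\bk)$ are the norms of $\Psi\mapsto(Y(\bk)\Psi)_{\bk}$ and $\Phi\mapsto\Av Y(\bk)\Phi(\bk)$. Both are at most $(\Av\|Y(\bk)\|^2)^{1/2}$. If $p\in\{q-1,q\}$, $r=p-\lfloor q/10K\rfloor$ and $d\le2K$, the coefficient in \eqref{eq:hoeff} is at least $1/2$. So Lemma~\ref{lem:apriori}(i) and symmetry give, for the part of $z(\bk)$ of degree at most $2K$,
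\begin{equation}\label{eq:zlow}
\|z^{\le2K}\|_{\rm col}\le CK,\qquad\|(1-\Av_{k_1})z^{\le2K}\|_{\rm col}\le CK\sqrt{K/q}=C\delta .
\end{equation}

To localize the energy, choose polynomials $\chi_l$, $1\le l\le q+2$, of degree at most $\sqrt N$, as follows. On $[-N,N]$ we require $0\le\chi_l\le1$, that $1-\chi_l$ be negligible for $|x-E|\le lN^{2/3}$, and that $\chi_l$ be negligible for $|x-E|\ge(l+\frac12)N^{2/3}$. The usual polynomial approximations of a step function have these properties. Set
\[
\Xi_l=\chi_l(H)\one_{\hat n\le N^6+lN}.
\]
By the maximum principle, $\|Y\|_y\le2\|Y\|$ if $Y$ changes $\hat n$ by at most $2\sqrt N$. In particular $\|\Xi_l\|_y\le2$. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:degree}
Let $p\le q$ and $|V|\le q^3$. The part of degree larger than $K$ of the function $\bk\mapsto\sg(\bk,V)U(S+\sum_{a\le p}k_a[s_a,t_a])$ has negligible row and column norms, for both values of $y$.
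\end{lemma}

\begin{lemma}\label{lem:energy}
Let $l\le q+1$ and $|S|\le4q^2$. The column $(1-\Xi_{l+1})z(\bk)\Xi_l$ and the operator $(1-\chi_{l+1}(H))U(S)\Xi_l$ are negligible, for both values of $y$.
\end{lemma}

For Theorem~\ref{thm:dyn} we need the two-point function inside a larger product, with an error relative to the norm of that product. We therefore make the following definition.

\begin{definition}\label{def:source}
A \emph{source} $X$ is a family of operators indexed by $S$ and $1\le l\le q$, of one of the two forms
\[
X=U(S)\Xi_l\qquad\text{or}\qquad X=\Av\Big[U\Big(S+\sum_{a\le q}i_a[0,t_a]\Big)z(\bi)\ \Big|\ i_1,\dots,i_r\Big]\Xi_l .
\]
In the second form $t_1=\dots=t_r=T$, the labels $\bx=(i_1,\dots,i_r)$ are called \emph{open}, and $X$ maps $\F$ to $L^2([N]^r;\F)$. Let $G(s,t)$ be the operation of adding a leg $j[s,t]$ with a new label $j$ and averaging over $j$. For a polynomial $P$ in these commuting operations, set
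\[
\|PX\|_*=\sup_{S,l}2^{-l-|S|/q}\|PX\|_y,\qquad \tn{PX}=\sup_{k\ge0}\ \sup_{X^{(k)}}N^{-2k/3}\|PX^{(k)}\|_* .
\]
Here $X^{(k)}$ is obtained from $X$ by \emph{freezing} $k$ of the labels $i_a$, open or averaged, at arbitrary values. For a monomial $P$ set $|PX|=\max_{P'\text{ divides }P}4^{\deg P'-\deg P}\tn{P'X}$.
\end{definition}

Freezing one coordinate of an $L^2$ function costs at most $\sqrt N$, so $|PX|\le N^4\e^{\nu W}$. Terms with $|S|>q^2$ or $l=q$ are thus negligible, and we disregard them. Clearly $\tn{G(s,t)PX}\le2^{1/q}\tn{PX}$. Our identities produce signs that depend on accidental equalities between labels. They are removed by the following lemma, also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:coinc}
Let $P$ be a monomial of degree at most $q^2$. Let $w$, with $|w|\le2$, depend only on which of the labels of $P$, $X$ and $S$ are equal. Suppose that $w=w_0(\bx)$ whenever each averaged label differs from all other labels. Then $PX$, with the weight $w-w_0$ placed inside the average, has norm $\tn{\cdot}$ at most $N^{-1/5}|PX|$.
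\end{lemma}

We call $w_0$ the \emph{generic value} of $w$. Below, $\bS$ is the sum of all legs of $S$, $P$ and $X$.

\begin{lemma}\label{lem:insert}
Let $P$ be a monomial of degree at most $q^2/2$. Let $x$ be a label of $\bS$ that is not open, and let $V$ be a sum of labels of $\bS$. Inserting $\tau_V(z_x+z_x^*)$ in $PX$ at any time $t$ gives an expression with norm $\tn{\cdot}$ at most $CK|PX|$ if $x$ belongs to $P$, and at most $CKN^{2/3}|PX|$ otherwise. Consequently, if $\deg P<q^2/2$,
\begin{equation}\label{eq:Gone}
\tn{(G(s,t)-1)PX}\le\frac{CKW}q\,|PX|\qquad\text{and}\qquad|PX|\le\tn{PX}.
\end{equation}
\end{lemma}

\begin{proof}
The inserted operator is the average of $\sg(\bk,V)(z(\bk)+z(\bk)^*)$ over $\bk=(x,\bk')$. Apply \eqref{eq:down} and \eqref{eq:up}, move $z(\bk)$ to the right of $z(\bi)$, and use Lemma~\ref{lem:energy}. The result is
\begin{equation}\label{eq:three}
\Av_{\bk}Y(\bk)z(\bk)\Xi_l+\Av_{\bk}z(\bk)^*Y'(\bk)-\ii\int_0^T\Av_{\bk}Y''_u(\bk)\dd u .
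\end{equation}
Here $Y$, $Y'$ and $Y''_u$ are obtained from $PX$ by fixing $x=k_1$, including a weight, and adding to $S$ the legs $\bk[0,t]$, $\bk[t,T]$ and $\bk[u,t]$ respectively. In $Y$ the index $l$ becomes $l+1$.

If $x$ belongs to $P$, Lemma~\ref{lem:coinc} bounds all three by $C|PX|$ for each $\bk$. If $x$ is an averaged label of $X$, freezing it costs a further factor $N^{2/3}$. If $x$ is not averaged, the three functions carry the factor $N\one_{k_1=x}$, whose $L^2$ norm is $\sqrt N$. In $Y$ and $Y'$ the weight has the form $\sg(\bk,V')$. So, by Lemma~\ref{lem:degree} with all other labels fixed, these functions have degree at most $K+1$ up to negligible errors. We may then replace $z(\bk)$ by $z^{\le2K}(\bk)$ in \eqref{eq:three}, and \eqref{eq:zlow} proves the first claim.

Integrating \eqref{eq:leg} gives the first bound in \eqref{eq:Gone}. Let $\eta$ be its negligible error. We show $|PX|\le\tn{PX}+\eta$ by induction on the degree. If $P=G(s,t)P'$, then $|P'X|\le\tn{P'X}+\eta\le\tn{PX}+\frac14|P'X|+2\eta$. Hence $\frac14|P'X|\le\tn{PX}+\eta$, as required.
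\end{proof}

We can now derive the large-$q$ Schwinger--Dyson equation in these norms.

\begin{lemma}\label{lem:sd}
For every monomial $P$ of degree at most $q^2/4$ and all $s<t$,
\[
\Big|\!\Big|\!\Big|\Big(q\,\partial_tG(s,t)-2\ii\sin v+2\int_s^tG(u,t)^q\dd u\Big)PX\Big|\!\Big|\!\Big|\le C\delta\,\tn{PX}.
\]
\end{lemma}

\begin{proof}
Let $I(s)$ be obtained from $PX$ by adding the leg $k_1[s,t]$, inserting $\sg(\bk,\bS(t))(z(\bk)+z(\bk)^*)$ at time $t$, and averaging over $\bk$. By \eqref{eq:leg}, $q\,\partial_tG(s,t)PX=\ii I(s)$.

The term $I(t)$ is the insertion of $\hbar\tau_{\bS(t)}H$. This operator commutes with the evolution between endpoints of legs, so we can move it to the far left, where it becomes $\hbar H$. By \eqref{eq:diff}, each of the $O(q^2)$ endpoints that we cross produces an insertion $\pm\hbar q^{-1}\tau_V(z_x+z_x^*)$. We cross the open legs last and bound their terms by Lemma~\ref{lem:apriori}(iii). The others are bounded by Lemma~\ref{lem:insert}. The total is at most $N^{-1/5}\tn{PX}$. By Lemma~\ref{lem:energy}, a factor $H-E$ on the left may be replaced by $(H-E)\chi_{l+2}(H)$, which has norm at most $N^{0.7}$. Hence
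\[
\tn{I(t)-2\sin v\,PX}\le CN^{-1/5}\tn{PX}.
\]

Now expand $I(s)-I(t)$ as in \eqref{eq:three}. In the first term, the function $Y=Y_s-Y_t$ is a difference, and $Y_s$ has the additional legs $k_1[0,s]+\bk'[0,t]$. Lemma~\ref{lem:coinc} and \eqref{eq:Gone} bound $\Av_{k_1}Y$ by $CKWq^{-1}\tn{PX}$ for each $\bk'$. Split $z^{\le2K}$ into its average over $k_1$ and the remainder. By \eqref{eq:zlow}, the first term is at most $C(K^2W/q+\delta)\tn{PX}$. The second term is treated in the same way.

By Lemma~\ref{lem:coinc}, the third term contributes to $\ii(I(s)-I(t))$ the amount
\[
\int_0^T\big(\pm G(s,u)-G(t,u)\big)G(t,u)^{q-1}PX\dd u+O\big(WN^{-1/5}\tn{PX}\big).
\]
The sign is negative exactly when $u\in[s,t]$, because then the path contains $k_1$ at time $u$. By \eqref{eq:Gone}, the integral equals $-2\int_s^tG(u,t)^qPX\dd u$ up to $CKW^2q^{-1}\tn{PX}$. All errors are $O(\delta)\tn{PX}$.
\end{proof}

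\begin{proposition}\label{pro:kernel}
For every source $X$, both values of $y$, and $0\le s\le t\le T$,
\begin{equation}\label{eq:kernel}
\tn{(G(s,t)^{p}-\Sigma(t-s))X}\le C\delta\,\e^{-\sqrt2(t-s)}\tn X\qquad\text{for }p\in\{q-1,q\}.
\end{equation}
Moreover, $\tn{G(s,t)^{q-k}X}\le C4^k\e^{-\sqrt2(t-s)}\tn X$ for $0\le k\le q$.
\end{proposition}

\begin{proof}
Define $\alpha_0=3$ and, for a large constant $C_0$,
\[
\alpha_{n+1}(t)=\min\Big\{3,\ |\Sigma(t)|\Big[\exp\Big(C_0\delta t+2\int_0^t\!\!\int_0^{t'}\alpha_n\Big)-1\Big]\Big\}.
\]
We claim that $\tn{(G(s,t)^q-\Sigma(t-s))PX}\le\alpha_n(t-s)\tn{PX}$ for $n\le W^2$ and all monomials $P$ of degree at most $(W^2-n)q$. The bound $3$ is trivial. Assume the claim for $n$, let $\deg P\le(W^2-n-1)q$, and put $Y(t)=G(s,t)^qPX$. Apply Lemma~\ref{lem:sd} to each of the $q$ factors, after separating their endpoints by amounts that tend to zero. With \eqref{eq:Gone}, \eqref{eq:Sigma} and the induction hypothesis for $G(s,t)^qP$, this gives
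\[
\Big|\!\Big|\!\Big|Y'(t)-\frac{\Sigma'(t-s)}{\Sigma(t-s)}Y(t)\Big|\!\Big|\!\Big|\le\Big(C_0\delta+2\int_0^{t-s}\alpha_n\Big)\tn{Y(t)}.
\]
Gr\"onwall's inequality for $Y(t)/\Sigma(t-s)$ gives the claim for $n+1$. Each step multiplies the omitted error by at most $\e^{CW^2}$, so this error is still negligible after $W^2$ steps.

Let $f''=4|\Sigma|f$ with $f(0)=0$ and $f'(0)=2C_0\delta$. Since $t|\Sigma(t)|$ is integrable, $f(t)\le C\delta t\le1$ on $[0,W]$. Therefore $|\Sigma|f$ is a supersolution of the recursion. The map $u\mapsto\min\{3,|\Sigma|(\e^u-1)\}$ is nondecreasing and $4$-Lipschitz, so $\alpha_n\le|\Sigma|f+3(8W^2)^n/(2n)!$. For $n=W^2$ the last term is at most $\e^{-W^2}$. With \eqref{eq:cos}, this proves \eqref{eq:kernel} for $p=q$. The other statements follow from \eqref{eq:Gone}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take the first kind of source in Proposition~\ref{pro:kernel}, with $y=0$, $s=0$ and $T=t$. Since $\Av\one(\bk)=1-O(\hbar)$,
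\[
\Big\|\Big(\frac1M\sum_{|A|=q}\Gamma_A\e^{-\ii tH}\Gamma_A-\Sigma(t)\e^{-\ii tH}\Big)\Xi_1\Big\|\le C\delta .
\]
Replace the exponential by its Taylor polynomial of degree $N^2$, which has negligible error on $[-N,N]$. Apply Lemma~\ref{lem:transfer} to $H(J)$, and to the resulting polynomial for all integers $E$ and all $t$ in an $N^{-2}$-net. It remains to take the matrix element in $\psi_a$, with $E$ the integer nearest to its $H(J)$-eigenvalue.
\end{proof}

\section{Proof of eigenstate thermalization}

For $0\le t\le W$ put
\[
F_t(\bi)=U_{t,0}(S+\bi[0,t])z(\bi)\Xi_l,\qquad X_r(t)=\Av[F_t(\bi)\mid i_1,\dots,i_r].
\]
Then $X_r(t)$ is a source with horizon $t$. When $S=0$ we have $F_t(\bi)=\sigma^{-1}\Gamma_A\e^{-\ii tH}a_A\Xi_l$, so $F_t$ is the transported gradient of the initial state. The main input for Theorem~\ref{thm:dyn} is the following bound, which we prove at the end of the section.

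\begin{proposition}\label{pro:key}
For $y=\frac12$ and $0\le t\le W$, we have $\tn{X_0(t)}\le C\e^{t/\sqrt2}$.
\end{proposition}

On outgoing states the weight $\e^{\hbar\hat n/2}$ grows like $\e^{t\cos v}$. By \eqref{eq:cos}, the proposition therefore expresses exponential decay.

Fix constants $\sqrt2<a_1<\dots<a_5<2\cos v-c$, depending only on $\varepsilon$. Call $\Psi\in\F$ \emph{localized} if $\|\Psi\|\le C$, $\|(H-E)\Psi\|\le C\sqrt N$ and $\|\hat n\Psi\|\le CN^5$. This property is preserved, with a larger constant, by $\e^{-\ii t(H-\theta\Pi)}$ for $|t|\le N$ and $|\theta|\le N^{1/10}$.

\begin{lemma}\label{lem:mourre}
Let $\Psi$ be localized and let $g$ be a fixed smooth function. Then $g(\Pi)\Psi$ is localized and
\begin{equation}\label{eq:commg}
\|[H,g(\Pi)]\Psi\|\le C\|g'(\Pi)\Psi\|+CN^{-2/5}.
\end{equation}
If $g'=h^2$, with $h$ real, smooth and supported in $[-a_5,a_5]$, then
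\begin{equation}\label{eq:mourre}
\langle\Psi,\ii[H,g(\Pi)]\Psi\rangle\ge c\|h(\Pi)\Psi\|^2-CN^{-2/5}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\ii[H,\Pi]=2\hbar^{-1}[z,z^*]$ and $\|[\hat n,\Pi]\|\le C$. The component of $\e^{\ii s\Pi}\Psi$ outside $\F_{n_0-2}$ is $O((1+|s|)N^{-2})$, so Lemma~\ref{lem:apriori}(ii) applies to these vectors. Since $\|\Pi\|\le3$, we may take $g$ compactly supported. Its Fourier representation and Duhamel's formula give
\[
\ii[H,g(\Pi)]\Psi=2(1-\Nc_1)g'(\Pi)\Psi+O(N^{-2/5}),\qquad[\Nc_1,g(\Pi)]\Psi=O(N^{-2/5}),
\]
and $\|[\hat n,g(\Pi)]\|\le C$. This proves the first two claims. It also shows that the left side of \eqref{eq:mourre} is $2\langle\Phi,(1-\Nc_1)\Phi\rangle+O(N^{-2/5})$, with $\Phi=h(\Pi)\Psi$. Now $\Nc_1=z^*z+O(1/q)$ and $4z^*z=(\hbar H)^2+\Pi^2-2[z,z^*]$. As $\Phi$ is localized,
\[
\langle\Phi,(1-\Nc_1)\Phi\rangle\ge(\cos^2v-a_5^2/4-C/q)\|\Phi\|^2-CN^{-2/5}.\qedhere
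\]
\end{proof}

The next lemma says that every single $z_j$ acts as a scalar on a state that has been outgoing for a time $W$.

\begin{lemma}\label{lem:out}
Let $\Phi$ be localized with $\Phi=\one_{\Pi\ge a_3}\Phi$, and put $\zeta=-\ii\e^{\ii v}$. For all $V\subset[N]$ with $|V|\le q$ and all $j\notin V$,
\[
\|(\tau_Vz_j-\zeta)\e^{-\ii WH}\Phi\|\le C\delta .
\]
\end{lemma}

\begin{proof}
Let $T=W$ and $Y=\e^{-\ii WH}\Xi_1$. By \eqref{eq:down}, $(\tau_Vz_j-\zeta)Y=\mathcal A+\mathcal B$, where
\begin{align*}
\mathcal A&=\Av[\sg(\bi,V)U(\bi[0,W])z(\bi)\mid i_1=j]\,\Xi_1,\\
\mathcal B&=-\ii\int_0^W\Av[\one(\bi)\sg(\bi,V)U(\bi[u,W])\mid i_1=j]\,\Xi_1\dd u-\zeta Y .
\end{align*}
We apply Lemma~\ref{lem:coinc}, counting the labels in $V$ as legs of length zero. Proposition~\ref{pro:key} gives $\|\mathcal A\|_{1/2}\le N\e^{W/\sqrt2}$. Proposition~\ref{pro:kernel}, \eqref{eq:Sigma} and the bound $\|U(j[u,W])-U(0)\|\le C(W-u)q^{-1/2}$ give $\|\mathcal B\|\le C\delta$.

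We now keep only the parts of these operators that increase $\hat n$ by a large amount. Let $f_0$ be smooth, supported in $[a_1,4]$ and equal to $1$ on $[a_2,3]$, and write $f_0(x/W)=\int f(\theta)\e^{\ii\theta x}\dd\theta$. For any operator $Z$ set
\[
Z^\theta=\e^{\ii\theta\hbar\hat n}Z\e^{-\ii\theta\hbar\hat n},\qquad Z^{\rm out}=\int f(\theta)Z^\theta\dd\theta .
\]
The part of $\mathcal A$ that raises $\hat n$ by $d$ has norm at most $\e^{-\hbar d/2}\|\mathcal A\|_{1/2}$. Hence $\|\mathcal A^{\rm out}\|\le N^2\e^{-(a_1-\sqrt2)W/2}\le N^{-1}$. Also $\|\mathcal B^{\rm out}\|\le C\delta$ and $z_j^\theta=\e^{-\ii\theta\hbar}z_j$, so $\|(\tau_Vz_j-\zeta)Y^{\rm out}\|\le C\delta$. Since $\|z_j\|\le C\sqrt q$, it remains to prove
\begin{equation}\label{eq:filter}
Y^{\rm out}\Phi=\e^{-\ii WH}\Phi+O(N^{-1/6}).
\end{equation}

By the decay of $f$, we need only consider $|\theta|\le N^{1/10}$. We have $H^\theta=H-\theta\Pi+O(\hbar\theta^2)$, and $\Xi_1^\theta\Phi=\Phi+O(N^{-1/6})$ because $\Phi$ is localized. Let $\Phi_t=\e^{-\ii t(H-\theta\Pi)}\Phi$. Apply \eqref{eq:mourre} with $g$ increasing from $0$ at $a_2$ to $1$ at $a_3$. Then $\langle\Phi_t,(1-g(\Pi))\Phi_t\rangle$ vanishes at $t=0$ and has derivative at most $CN^{-2/5}$. So $\|\one_{\Pi<a_2}\Phi_t\|^2\le CWN^{-2/5}$ for $0\le t\le W$. By Duhamel's formula, with $\Pi_+=\max(\Pi,a_2)$,
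\[
Y^{\rm out}\Phi=\int f(\theta)\e^{-\ii W(H-\theta\Pi_+)}\Phi\dd\theta+O(N^{-1/6}).
\]
Each Trotter approximation of the exponential is a trigonometric polynomial in $\theta$ with frequencies in $[a_2W,3W]$. Integration against $f$ therefore evaluates it at $\theta=0$, which proves \eqref{eq:filter}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
The set of admissible vectors is invariant under the dynamics, so it suffices to treat $T=q^3$. We first prove that, for localized $\Psi,\Psi'$ and $\Psi_t=\e^{-\ii tH}\Psi$,
\begin{equation}\label{eq:fock}
\frac1T\int_0^T|\langle\Psi'_t,\Gamma_B\Psi_t\rangle|\dd t\le C\delta .
\end{equation}
Let $b(t)=\|\one_{|\Pi|\le a_4}\Psi_t\|+\|\one_{|\Pi|\le a_4}\Psi'_t\|+N^{-2/5}$. Integrating \eqref{eq:mourre} in time, with $h=1$ on $[-a_4,a_4]$, gives $\int_{-T}^Tb^2\le C$. Hence $T^{-1}\int_{-T}^Tb\le Cq^{-3/2}$.

Let $g$ be smooth, zero below $a_3$ and one above $a_4$, and set $\Psi_t^\pm=g(\pm\Pi)\Psi_t$. Then $\Psi_t=\Psi_t^++\Psi_t^-+O(b(t))$, and $(\partial_t+\ii H)\Psi^+_t=O(b(t))$ by \eqref{eq:commg}. By \eqref{eq:diff} and telescoping,
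\[
Z_B:=\hbar^{-1}(\tau_B-1)z=-\frac1q\sum_{j\in B}\tau_{B\cap[j-1]}z_j,\qquad [H,\Gamma_B]=\Gamma_BZ_B-Z_B^*\Gamma_B .
\]
Lemma~\ref{lem:out}, applied to $\Phi=\Psi^+_{t-W}$, gives
\[
\Big\|\Big(Z_B+\frac{|B|}q\zeta\Big)\Psi_t^+\Big\|\le\frac{C|B|}q\Big(\delta+\sqrt q\int_{t-W}^tb\Big),
\]
and likewise for $\Psi'$. Put $u(t)=\langle\Psi_t'^+,\Gamma_B\Psi_t^+\rangle$ and $\gamma=2|B|\cos v/q\ge1/q$. Since $\zeta-\bar\zeta=-2\ii\cos v$, we obtain
\[
|u'(t)+\gamma u(t)|\le C\gamma\Big(\delta+\sqrt q\int_{t-W}^tb+q\,b(t)\Big).
\]
It follows that $T^{-1}\int_0^T|u|\le C(q/T+\delta+q^{-1/2})\le C\delta$. The unitary $(-1)^{\hat n}$ commutes with $\Gamma_B$ and reverses the signs of $H$ and $\Pi$. So the same bound, at energy $-E$ and on $[-T,0]$, controls $\langle\Psi_t'^-,\Gamma_B\Psi_t^-\rangle$. The mixed terms are $O(N^{-1/2})$, because $\|[\Pi,\Gamma_B]\|\le2\hbar\|Z_B\|$ and $g(\Pi)g(-\Pi)=0$. This proves \eqref{eq:fock}.

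We return to the random matrix. By Lemma~\ref{lem:transfer}, we may assume that $\|H(J)\|\le N$ and $\|[H(J),\Gamma_B]\|\le q$ for all $B$. The integrand in the theorem is then the modulus of a $q$-Lipschitz function. So it suffices to bound, on the range of $\one_{I_\varepsilon}(H_q)$, the compressions of
\[
O_s=\frac1T\int_0^Ts(t)\,\e^{\ii tH(J)}\Gamma_B\e^{-\ii tH(J)}\dd t,
\]
where $s$ is one of the $4^{q^5}$ step functions with mesh $q^{-2}$ and values in $\{\pm1,\pm\ii\}$.

Let $\varphi(x)=(1-(x-E)^2/4N^2)^N$. Then $\varphi(H)$ maps unit vectors of $\F_{N^5}$ to localized vectors, and $\varphi\ge\frac12$ for $|x-E|\le\sqrt N$. Apply \eqref{eq:fock} and Lemma~\ref{lem:transfer} to $\varphi(H(J))O_s\varphi(H(J))$, with the exponentials replaced by Taylor polynomials of degree $N^2$. There are at most $\e^N$ choices of $s$, $B$ and the integer $E$. Thus, with probability at least $1-\e^{-N^2}$, the compression of $O_s$ to every admissible spectral interval of $H(J)$ of length $\sqrt N$ has norm at most $C\delta$.

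Finally, average $\e^{\ii tH(J)}O_s\e^{-\ii tH(J)}$ against a rescaled Schwartz function of integral one with Fourier support in $[-\frac12\sqrt N,\frac12\sqrt N]$. This changes $O_s$ by $O(q/\sqrt N)$. The result is block tridiagonal with respect to intervals of length $\frac12\sqrt N$, and its admissible blocks have norm $O(\delta)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth} and Corollary~\ref{cor:sub}]
For eigenvectors the integrand in Theorem~\ref{thm:dyn} is constant. For the corollary, write $O=\sum_Bc_B\Gamma_B$, with $2^k$ terms. Then $c_\emptyset=\tr O$ and $\sum_B|c_B|^2\le\|O\|^2$, and Cauchy--Schwarz concludes.
\end{proof}

It remains to prove the main input.

\begin{proof}[Proof of Proposition~\ref{pro:key}]
Throughout, $y=\frac12$. Set
\[
\rho=q^{-1/4},\qquad\beta=\cos v+2^{-1/2},\qquad\Lambda(t)=\int_0^t\Sigma,\qquad\omega(t)=\exp\int_0^t(\beta-\Re\Lambda).
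\]
By \eqref{eq:Sigma} and \eqref{eq:cos}, $\omega(t)\asymp\e^{t/\sqrt2}$ and $\beta\ge\sqrt2+c$. For $s\le t$, let $X_r(t,s)$ be the source obtained from $X_r(t)$ by ending one averaged leg at time $s$. Put $Q_0=1$ and $Q_r=Q$ for $r\ge1$, and define
\[
\Theta_1=\sup_{r\le W,\ t\le W}\frac{\rho^r\|Q_rX_r(t)\|_*}{\omega(t)},\qquad
\Theta_2=\sup_{r\le W,\ s\le t\le W}\frac{\rho^r\|X_r(t,s)-X_r(t)\|_*}{\omega(t)\e^{\nu(t-s)}} .
\]
The number $\Theta=1+\Theta_1+\Theta_2$ is finite. For all $r$ and $s\le t$,
\begin{equation}\label{eq:boot}
\tn{X_r(t,s)}\le C\Theta\rho^{-r}\omega(t)\e^{\nu(t-s)} .
\end{equation}
For the norm $\|\cdot\|_*$, this holds by definition if $r\le W$, and by the trivial bound $N^4\e^{\nu W}$ if $r>W$. Freezing $k$ labels is controlled by opening them, at a cost $N^{k/2}\rho^{-k}\le N^{2k/3}$. If the label $j$ of the shorter leg is frozen, we first add $j[s,t]$ to $S$. This proves \eqref{eq:boot}, so it suffices to show that $\Theta\le C$.

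\smallskip\noindent\emph{Step 1: exchanging two derivatives.}
Define
\[
R_t(\bk,\bi)=-\ii\one(\bk)\int_0^t\sg(\bk,S(u))\,U_{t,0}(S+\bi[0,t]+\bk[u,t])z(\bi)\Xi_l\dd u .
\]
By \eqref{eq:down},
\[
\Omega_t(\bk,\bi):=z(\bk)F_t(\bi)-\sg(\bk,\bi)R_t(\bk,\bi)=U_{t,0}(S+\bi[0,t]+\bk[0,t])z(\bk)z(\bi)\Xi_l .
\]
Partial derivatives commute, so $\Omega_t(\bk,\bi)=\sg(\bk,\bi)\Omega_t(\bi,\bk)$. Hence
\begin{equation}\label{eq:exchange}
z(\bk)F_t(\bi)=\sg(\bk,\bi)R_t(\bk,\bi)-R_t(\bi,\bk)+\sg(\bk,\bi)z(\bi)F_t(\bk).
\end{equation}
Write $X'_r(t)$ for $X_r(t)$ with the weight $\sg(\bi,S(t))$. Its generic value is a sign, so Lemma~\ref{lem:coinc} gives
\begin{equation}\label{eq:prime}
\|X'_r(t)\|_*\le C\Theta\rho^{-r}\omega(t),\qquad\|X'_1(t)\|_*\le(1+o(1))\Theta\rho^{-1}\omega(t).
\end{equation}

\smallskip\noindent\emph{Step 2: the bound on $\Theta_2$.}
Let $r\le W$. Let $j$ be the label of the shorter leg in $X_r(t,s)$, and let $\bi''$ be the other labels of $\bi$, among them the open ones $\bx$. With $\bk=(j,\bk')$, \eqref{eq:leg} gives
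\[
q\,\partial_sX_r(t,s)=\ii\Av\big[\sg(\bk,S(s)+\bi'')\,U_{t,s}(S+\bi''[s,t])\big(z(\bk)^*+z(\bk)\big)F_s(\bi)\ \big|\ \bx\big].
\]
Apply \eqref{eq:up} to $z(\bk)^*$ and \eqref{eq:exchange} to $z(\bk)$. We bound the five resulting terms in $\|\cdot\|_*$, in units of the right side of \eqref{eq:boot}. Weights are removed by Lemma~\ref{lem:coinc}.
\begin{enumerate}
\item The term with $z(\bk)^*$ on the left. For fixed $\bk'$, the remaining factor is $X_{r+1}(t)$, with $j$ open and $\bk'[s,t]$ added to $S$. Lemma~\ref{lem:degree} and \eqref{eq:zlow} give the bound $CK/\rho$.
\item The integral in \eqref{eq:up} gives $\int_s^tG(s,u)^{q-1}X_r(t,u)\dd u$, which is at most $CW$.
\item The term $R_s(\bk,\bi)$ gives $\int_0^sG(u,s)^{q-1}X_r(t,u)\dd u$. This is at most $C$, by Proposition~\ref{pro:kernel} and $\nu<\sqrt2$.
\item For fixed $\bx$, the term $R_s(\bi,\bk)$ gives $\int_0^sG(u,t)^{q-1-r}X_0(s,u)\dd u$. Here $\bx[u,t]$ is added to $S$, and the horizon of the source is extended to $t$, which costs $\e^{\nu(t-s)}$ by \eqref{eq:nu}. Proposition~\ref{pro:kernel} gives the bound $C(4\rho)^r$.
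\item The last term is, up to a phase, $\Av[U_{t,s}(S+\bi''[s,t])h(\bi'')\mid\bx]$ with $h=L_{q-1}X_1'(s)$. By Lemma~\ref{lem:degree} we may replace $h$ by $h^{\le2K}$. As for \eqref{eq:zlow}, the norm of $h^{\le2K}$ is at most twice that of $L_{q-1-\lfloor q/10K\rfloor}X'_1(s)$. Lemma~\ref{lem:apriori}(iv), \eqref{eq:prime} and \eqref{eq:nu} give the bound $C\sqrt q/\rho$.
\end{enumerate}
Integrating in $s$, we find
\begin{equation}\label{eq:theta2}
\Theta_2\le CWq^{-1/4}\Theta=o(\Theta).
\end{equation}

\smallskip\noindent\emph{Step 3: the equation for $X_r(t)$.}
Let $r\le W$ and $\bi=(\bx,\bi')$, where $\bi'$ has length $m=q-r$. Call a term \emph{small} if its norm $\|\cdot\|_*$ is $o(\Theta\rho^{-r}\omega(t))$, uniformly in $r$ and $t$. With $\tau=\tau_{S(t)+\bx}$,
\begin{equation}\label{eq:top}
\ii\partial_tX_r=(\tau H)X_r+\Av\Big[\frac{\sg(\bk,\bi')-1}\hbar\,\tau\big(z(\bk)^*+z(\bk)\big)F_t(\bi)\ \Big|\ \bx\Big].
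\end{equation}
Set $c_s=\hbar^{-1}(-2/N)^s\binom qs\binom mss!$, so that $c_1=-m/q$ and $|c_s|\le\hbar^{s-1}$. By \eqref{eq:sign}, the part of \eqref{eq:top} containing $z(\bk)^*$ is
\[
\sum_{s\ge1}c_s\Av_{\bu\in[N]^s}(\tau z_{\bu}^*)X_{r+s}(\bx,\bu).
\]
The terms $s\ge2$ have a small sum, by Lemma~\ref{lem:apriori}(i) and \eqref{eq:boot}. In the term $s=1$, replacing $z_u$ by $z$ costs $\|\Nc_1-\Nc_0\|^{1/2}\|X_{r+1}\|_*$, which is small because $q^{-1/2}\ll\rho$. By Lemma~\ref{lem:apriori}(iii), this part and $(\tau H)X_r$ add up to $\tau_{S(t)}(H-z^*)X_r$ plus a small term.

In the part containing $z(\bk)$ we substitute \eqref{eq:exchange}. For its first two terms we use that, for tuples with distinct entries,
\[
\sg(\bk,\bi')-1=-2w\sum_{a,b}\one_{k_a=i'_b},\qquad w=\frac{\one_{|\bk\cap\bi'|\text{ odd}}}{\max(1,|\bk\cap\bi'|)} .
\]
By symmetry, the factor $(\sg(\bk,\bi')-1)/\hbar$ may thus be replaced by $c_1w$ together with the constraint $k_1=i_1'$. The generic value of $w$ is then $1$. By Lemma~\ref{lem:coinc}, the first term of \eqref{eq:exchange} contributes
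\[
-\ii\frac mq\int_0^tG(u,t)^{q-1}X_r(t,u)\dd u+\text{small}=-\ii\Lambda(t)X_r(t)+\text{small}.
\]
For the equality we used Proposition~\ref{pro:kernel}, \eqref{eq:boot}, \eqref{eq:theta2} and $\nu<\sqrt2$. The second term is bounded by $C4^r\Theta\omega(t)$, as in item 4 above, so it is small if $r\ge1$. In the third term, \eqref{eq:sign} gives
\[
-\sum_{s\ge1}c_s\Av_{\bu\in[N]^s}z_{\bx\bu}X'_s(\bu).
\]
Fixing $s-1$ labels of $\bu$ bounds the $s$-th summand by $(\hbar\sqrt N)^{s-1}\|L_{r+s-1}\|\,\|X_s'\|_*$. We use Lemma~\ref{lem:apriori}(iv) for $s\le q/2$, and the trivial bound $\|L_{r+s-1}\|\le\sqrt{Nn_0}$ otherwise. The sum over $s\ge2$ is then small, and the summand $s=1$ is $\frac mqL_rX_1'$.

For $r=0$ there is a cancellation. The last two terms of \eqref{eq:exchange} add up to $\Omega_t(\bk,\bi)$, and $(\sg(\bk,\bi)-1)\Omega_t(\bk,\bi)$ is antisymmetric under $\bk\leftrightarrow\bi$. So in these terms we may replace the factor $\sg(\bk,S(t))$, which comes from $\tau$, by $\sg(\bk,S(t))-1$. The second term then has generic weight zero and is small. In the third, $X_1'(j)$ is replaced by $-2\one_{j\in S(t)}X_1(j)$, up to $O(N^{-1/5}\Theta\omega/\rho)$. Since $\|L_0\|$ and $\|z_j\|$ are $O(\sqrt q)$ and $\Av_j\one_{j\in S(t)}\le q^2/N$, this term is small too.

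We have shown that
\begin{equation}\label{eq:final}
\partial_tQ_rX_r=\big(-\ii\tau_{S(t)}(H-z^*)-\Lambda(t)\big)Q_rX_r-\ii\one_{r\ge1}\frac mqQL_rX_1'+\text{small}.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
The choice $y=\frac12$ makes the first generator Hermitian up to $O(\hbar)$, since
\[
\e^{\hbar\hat n/2}(H-z^*)\e^{-\hbar\hat n/2}=(1-\hbar/2)H+O(\hbar).
\]
By Lemma~\ref{lem:apriori}(iv) and \eqref{eq:prime}, the term $QL_rX_1'$ is small for $r\ge2$, and has norm at most $(\sqrt2+o(1))\Theta\rho^{-1}\omega(t)$ for $r=1$. Also $\|X_r(0)\|_*\le C$ by Lemma~\ref{lem:apriori}(i). Duhamel's formula for \eqref{eq:final} and the definition of $\omega$ now give
\[
\frac{\rho^r\|Q_rX_r(t)\|_*}{\omega(t)}\le C+(\sqrt2+o(1))\Theta\int_0^t\e^{-\beta(t-s)}\dd s .
\]
With \eqref{eq:theta2} we obtain $\Theta\le C+(\sqrt2/\beta+o(1))\Theta$. Since $\beta\ge\sqrt2+c$, it follows that $\Theta\le C$.
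\end{proof}

\appendix
\titleformat{\section}[block]{\normalfont\filcenter}{\large\Alph{section}.}{.7em}{\large\scshape}
\section{Additional technical results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
All operators are conjugated by $\e^{y\hbar\hat n}$. Call the function $g$, and fix $R\subset[p]$ of size $r\le\sqrt K$. Let $\Delta_ag$ be $g$ minus the same expression with $k_a$ deleted from both the sign and the path. Then $(1-\Av_{k_a})g=(1-\Av_{k_a})\Delta_ag$. Given $\bk$, call $a\in R$ \emph{good} if $k_a\notin V$ and $k_a$ differs from the other $k_b$, $b\in R$.

For each good $a$, replace $\tau_{k_a}$ in the generator by $1+\xi_a(\tau_{k_a}-1)$, with $\xi_a\in\mathbb C$. By Lemma~\ref{lem:apriori}(iii), the generator has anti-Hermitian part $O(1)$ when all $|\xi_a|\le\sqrt q/r$. So the evolution is bounded by $\e^{CW}$ on this polydisc. The iterated difference over the good indices is the integral of the mixed $\xi$-derivative over the unit cube. If $b$ indices are not good, Cauchy's estimate therefore gives
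\[
\Big\|\prod_{a\in R}\Delta_ag(\bk)\Big\|\le\e^{CW}2^b(Cr/\sqrt q)^{r-b}.
\]
Reveal the labels in order. At least $b/2$ of them fall in $V$ or repeat an earlier one, and each does so with conditional probability at most $2q^3/N$. Hence $\Av(Cq)^b\le2$, and
\[
\Av\Big\|\prod_{a\in R}\Delta_ag\Big\|^2\le\e^{CW}(Cr^2/q)^r .
\]
For a Hilbert space valued $f$ we have $\sum_{|R|=r}\|\prod_{a\in R}(1-\Av_{k_a})f\|^2=\sum_d\binom dr\|f^{=d}\|^2$. Apply this to $g\Psi$ and $g^*\Psi$. The squared column and row norms of $g^{>K}$ are at most $\binom Kr^{-1}\binom qr\e^{CW}(Cr^2/q)^r\le\e^{CW}(Cr^2/K)^r$. This is negligible for $r=\lfloor c\sqrt K\rfloor$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
We first bound the random matrices $Y_k=\ad_{H(J)}^k\gamma_j$; related moment estimates appear in \cite{CZZ26}. A commutator $[\Gamma_{A_k},\cdots[\Gamma_{A_1},\gamma_j]\cdots]$ has norm at most $2^k$, and vanishes unless each $A_a$ meets $\{j\}\cup A_1\cup\dots\cup A_{a-1}$. Expand $\mathbb E\tr|Y_k|^N$ by Wick's formula, which has at most $(kN)^{kN/2}$ pairings. For each pairing, choose the $kN/2$ sets in order of the smallest depth $a$ at which they occur. Each set must then meet a previously determined set of size at most $kq$, which has probability at most $kq^2/N$. Since $\sigma^2M\le\hbar^{-1}$,
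\[
\mathbb E\tr|Y_k|^N\le\big(kN\cdot4\hbar^{-1}\cdot kq^2/N\big)^{kN/2}=(2k^2N)^{kN/2}.
\]
So, with probability at least $\frac12$, we have $\|H(J)\|\le N$ and $\|Y_k\|\le(3k\sqrt N)^k$ for all $k\ge1$.

The proof of \eqref{eq:NI} also works with $n=\lfloor0.9^{-q/2}\rfloor$ in place of $n_0$, and gives $\|z\|\le C$ on $\F_n$. Let $e\in\mathbb R^M$ be a unit vector, and apply $z$ to the $n$-th Hermite polynomial of $e\cdot J$ times a constant vector. We get $\sqrt n\,\hbar\|H(e)\|\le C$, so $J\mapsto H(J)$ is $\e^{-q/50}$-Lipschitz. By Gaussian isoperimetry, the $R$-neighborhood of an event of probability at least $\frac12$ has probability at least $1-\e^{-R^2/2}$. We take $R=\e^{q/100}$ and conclude that $\|Y_k\|\le(4k\sqrt N)^k$ for all $k\le W^5$, outside an event of probability $\exp(-\e^{q/50}/2)$. Hypercontractivity says that $\|f\|_4\le3^{d/2}\|f\|_2$ for Hilbert space valued Gaussian polynomials of degree $d$ \cite{Jan97}. Hence this event carries at most half of the norm of any $f\in\F$. Taking $f=Y_k\Psi$ shows that $Y_k$ has norm at most $(8k\sqrt N)^k$ on $\F_{5N^6}$.

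Now let $k=W^5$, and let $Y$ be either $\gamma_j$ or the column $z(\bk)$. The Leibniz rule and $[H,a_A]=-\sigma\Gamma_A$ give $\|\ad_H^kY\|\le N^4(Cqk\sqrt N)^k$ on $\F_{5N^6}$. Let $\Delta=N^{0.6}$. Choose $f$ with $\int f=1$, Fourier support in $[-1,1]$ and $|f(u)|\le C\e^{-\sqrt{|u|}}$, and set
\[
\mathcal MY=\int f(u)\e^{\ii uH/\Delta}Y\e^{-\ii uH/\Delta}\dd u .
\]
Integration by parts gives $1-\mathcal M=\Delta^{-1}\mathcal M'\ad_H$, where $\mathcal M'$ is an average of the same form whose kernel also has stretched exponential decay. Up to negligible errors, $(\mathcal M')^k$ involves only times at most $1$, during which $\F_{4N^6}$ stays in $\F_{5N^6}$. So on $\F_{4N^6}$ the operator $(1-\mathcal M)^kY$ has norm at most $N^4(Cqk\sqrt N/\Delta)^k$, which is negligible. On the other hand, $Y-(1-\mathcal M)^kY$ only connects eigenvalues of $H$ at distance at most $\Delta$.

Consequently $(1-\chi'(H))Y\chi(H)$ is negligible on $\F_{3N^6}$ whenever $\chi,\chi'$ are polynomial cutoffs of degree at most $\sqrt N$, with $\chi$ negligible outside an interval and $1-\chi'$ negligible on the $\Delta$-neighborhood of that interval. This gives the first claim for $y=0$. The operator $U(S)$ is a product of unitaries commuting with $H$ and of at most $8q^2$ fermions. For a fermion $Y$,
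\[
\|(1-\chi'(H))Y\Psi\|\le\|(1-\chi(H))\Psi\|+\|(1-\chi'(H))Y\chi(H)\Psi\| .
\]
We iterate this along nested cutoffs with spacing $2\Delta$. Since $q^2\Delta\ll N^{2/3}$, the second claim follows for $y=0$. Finally, both operators have norm at most $N^4\e^{CW}$ after conjugation by $\e^{\hbar\hat n}$, so the three lines theorem gives the case $y=\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coinc}]
There are $d\le3q^2$ labels. Fix the values of the open ones. A \emph{pattern} $\pi$ is a partition of the averaged labels together with the distinct values of the other labels, in which no block contains two of these values. Its rank $k$ is the number of independent equalities that it imposes. By M\"obius inversion,
\[
w=\sum_\pi c_\pi\one[\text{the equalities of $\pi$ hold}].
\]
The pattern of rank zero has coefficient $w_0$. For a block of size $b$, the absolute values of the M\"obius function add up to at most $b^b$, so $|c_\pi|\le2(2k)^{2k}\le2(2d)^{2k}$. Patterns of rank $k$ can be indexed by at most $d^{2k}$ lists of pairs of labels, and the equalities of each hold with probability $N^{-k}$.

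Condition on these equalities and fix the values of all labels in nontrivial blocks. At most $2k$ of these labels belong to $P$. They pass into $S$, at a cost $4\cdot2^{1/q}$ each. A block contains at most one label of $\bi$, since otherwise $z(\bi)=0$. So at most $k$ labels of $\bi$ are newly frozen, at a cost $N^{2/3}$ each. The total is at most
\[
\sum_{k\ge1}\big(Cd^4N^{-1/3}\big)^k|PX|\le N^{-1/5}|PX|.\qedhere
\]
\end{proof}

\end{document}
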